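\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{Assumption}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title{Uniqueness and non-uniqueness for nonlinear Fokker--Planck equations
with matrix diffusion and for their probabilistic representation.}
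\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Summary:} We study the equation
$\partial_tu=D^2\!:\!A(x,u)-\dv B(x,u)$, where $A$ is matrix valued and
uniformly increasing in $u$, together with the McKean--Vlasov equation which
represents it. If $A$ is continuously differentiable in $u$, every finite
measure is the initial value of at most one non-negative integrable
distributional solution, and the McKean--Vlasov equation has at most one weak
solution. No boundedness, Sobolev regularity or entropy condition is imposed.
If $A$ is only Lipschitz in $u$, both statements fail in every dimension
$d\ge2$, even for smooth initial densities. The main tool for uniqueness is the
linear Fokker--Planck equation with measurable coefficients obtained by freezing
the solution.

\medskip
{\bf 2020 AMS classification}: 35Q84, 35K55, 35A02, 35B65, 60H10, 60H30.

\section{Introduction}

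Let $d\ge1$, $T>0$ and $0<\lambda\le1\le\Lambda$. We are given Borel maps $A$ and
$B$ on $\R^d\times[0,\infty)$, with values in the symmetric $d\times d$ matrices
and in $\R^d$ respectively. The following conditions hold throughout.

\begin{Assumption}\label{A}
For all $x,y\in\R^d$ and $0\le s\le r$:
\begin{itemize}
\item $A(x,0)=0$ and $\lambda(r-s)I\le A(x,r)-A(x,s)\le\Lambda(r-s)I$;
\item $|A(x,r)-A(y,r)|\le\Lambda r|x-y|$;
\item $B(x,0)=0$ and $|B(x,r)-B(x,s)|\le\Lambda(r-s)$.
\end{itemize}
\end{Assumption}

Writing $D^2\!:\!M=\sum_{i,j}\partial_i\partial_jM_{ij}$, we consider
\begin{equation}\label{FP}
\partial_tu=D^2\!:\!A(x,u)-\dv B(x,u),\qquad u(0,\cdot)=\mu,
\end{equation}
where $\mu$ is a finite non-negative measure. Solutions are understood in the
sense of distributions, see Definition \ref{Dsol}. If $\mu$ is a probability,
the microscopic model behind \eqref{FP} is
\begin{equation}\label{SDE}
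\left\{\begin{array}{l}
dX_t=\sigma(X_t,u(t,X_t))\,dW_t+\mathfrak b(X_t,u(t,X_t))\,dt,\\
{\rm Law}(X_t)=u(t,x)\,dx,\qquad{\rm Law}(X_0)=\mu,
\end{array}\right.
\end{equation}
with $\sigma(x,r)=\sqrt{2A(x,r)/r}$ and $\mathfrak b(x,r)=B(x,r)/r$. The values
at $r=0$ play no role, because $u(t,X_t)>0$ a.s.

\begin{defi}\label{DC1}
\begin{itemize}
\item $A$ is {\bf isotropic} if it is a scalar function times $I$.
\item $A$ is {\bf of class $C^1$} if $A'=\partial_rA$ exists and is uniformly
continuous on $\R^d\times[0,k]$ for every $k$.
\end{itemize}
\end{defi}

The isotropic case is well understood. Brezis and Crandall \cite{BC} proved
uniqueness of bounded distributional solutions of $\partial_tu=\Delta\beta(u)$,
and Pierre \cite{Pi} treated measures as initial data. In \cite{BlRR,BeR}
uniqueness comes from a lemma on the linear equation $\partial_tz=\Delta(az)$
with $a$ only measurable, and this lemma also yields the probabilistic
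representation. Barbu, R\"ockner and Russo \cite{BRR} carried that scheme over
to equations with multiplicative noise. Drifts are covered in \cite{BR21,BR23},
and non-local operators in \cite{dTEJ}. In all these works the diffusion is a
fixed linear operator applied to one scalar function. Its resolvent provides the
negative norm in which two solutions are compared.

No such operator is available for a general matrix $A$. In that case Barbu and
R\"ockner \cite{BR20} constructed solutions of \eqref{FP} and \eqref{SDE} for
smooth coefficients. Uniqueness is known among smooth or finite energy densities
\cite{JM,BJ}, and among entropy or kinetic solutions \cite{CP}. An arbitrary
weak solution of \eqref{SDE}, however, only supplies a distributional solution
of \eqref{FP}. The frozen linear equation has measurable matrix coefficients,
for which uniqueness may fail \cite{Na}. To the best of our knowledge, it has
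remained open whether distributional solutions of \eqref{FP} are unique, and
whether \eqref{SDE} has weak uniqueness. We know of no answer even for a general
smooth $A=A(u)$, with $B=0$ and bounded solutions.

We answer both questions.
\begin{itemize}
\item If $A$ is of class $C^1$, every non-negative $L^1_{\rm loc}$ solution is
H\"older continuous (Theorem \ref{Tweyl}). For every $\mu$, \eqref{FP} has at
most one solution and \eqref{SDE} has weak uniqueness (Theorems \ref{Tuniq} and
\ref{Tsde}).
\item Assumption \ref{A} alone is not enough. For every $d\ge2$ there is a
diagonal Lipschitz $A=A(u)$ for which both problems have infinitely many
solutions (Theorem \ref{Tnon}).
\end{itemize}
Degenerate matrices $A'$ are not treated here.

The starting point is the method of \cite{BRR}. There the solution is frozen in
the coefficient, an estimate of Krylov type improves the integrability of the
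frozen densities \cite[Proposition 4.2]{BRR}, and a linear uniqueness lemma
concludes \cite[Theorem 5.1]{BRR}. We freeze twice. First we compare $u$ with a
constant $m\le u$. Up to a small error, $u-m$ is a \emph{non-negative} solution
of a linear equation with measurable coefficients. Krylov's estimate applies to
it on all small cylinders, and no uniqueness is needed for this. It shows that
the values of $u$ far above $m$ contribute only a small fraction of the
oscillation of $u$. Near $m$ the map $A$ is almost affine, so the oscillation
decays. Once continuity is known, we freeze between two solutions, and now the
linear equation does have uniqueness.

The counterexample defeats the first step. The derivative $A'$ keeps turning as
$u$ approaches either end of the interval in which the solution oscillates.

Several ingredients are borrowed. The two linear estimates of Section \ref{S3}
go back to Fabes and Stroock \cite{FS}, see also \cite{Es,SY}; we include proofs
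in the form we need. The covering argument of Section \ref{S4} is in the spirit
of \cite{CaP}, and regularity of flat solutions is a theme of \cite{Sa}.
Section \ref{S7} uses convex integration in its Baire category form
\cite{Ki,DS}. Our configuration is related to the $T_N$ configurations used for
elliptic and parabolic \emph{systems} in \cite{MS,MRS}, and to the staircase
laminates of \cite{Fa}. Here the equation is scalar and strictly monotone.

The plan is the following. Section \ref{S2} fixes the definitions and lists the
classical results we use. Section \ref{S3} studies the frozen equation.
Section \ref{S4} proves continuity wherever $u$ has a finite lower limit, and
Section \ref{S5} shows that this is the case everywhere. Section \ref{S6}
contains the uniqueness theorems and Section \ref{S7} the counterexample, whose
geometric part is in the Appendix.

\section{Preliminaries}\label{S2}

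Points of $\R^{1+d}$ are written $P=(t,x)$. We use the metric
$|P-P'|=\max(|t-t'|^{1/2},|x-x'|)$. Its open balls $Q_r(P)$ are called
cylinders, and $\theta Q$ is the cylinder concentric to $Q$ with $\theta$ times
its radius. The mean of $f$ over $Q$ is $\av fQ$. Unless otherwise indicated,
$C$ depends only on $d,\lambda,\Lambda$. We fix
\[
p=\frac{d+1}d,\qquad q=\frac{1+p}2,\qquad\text{so that }1<q<p .
\]

\begin{defi}\label{Dsol}
\begin{enumerate}
\item A {\bf local solution} on an open set $U\subset\R^{1+d}$ is a non-negative
$u\in L^1_{\rm loc}(U)$ which satisfies the equation in \eqref{FP} in the sense
of distributions.
\item A {\bf solution of \eqref{FP}} is a non-negative
$u\in L^1((0,T)\times\R^d)$ such that, for all
$\varphi\in C_c^\infty([0,T)\times\R^d)$,
\[
\iint\big(u\,\partial_t\varphi+A(x,u)\!:\!D^2\varphi+B(x,u)\cdot\nabla\varphi\big)
+\int\varphi(0,\cdot)\,d\mu=0 .
\]
\item A {\bf weak solution of \eqref{SDE}} is a weak solution on $[0,T)$ of the
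first line of \eqref{SDE}, for some Borel $u$, such that $X_0$ has law $\mu$ and
$X_t$ has density $u(t,\cdot)$ for a.e.\ $t$.
\end{enumerate}
\end{defi}

\begin{rem}\label{Rsup}
By It\^o's formula, the density of a weak solution of \eqref{SDE} solves
\eqref{FP}. Conversely, let $u$ solve \eqref{FP} with $\mu$ a probability. Since
$|A|+|B|\le2\Lambda u$, mass is conserved, and $u$ has a narrowly continuous
version solving a linear Fokker--Planck equation with bounded coefficients. By
the superposition principle \cite[Theorem 2.6]{Fi}, this is the family of
marginal laws of a solution of the corresponding martingale problem. Hence $u$
is the density of a weak solution of \eqref{SDE}.
\end{rem}

In the following classical facts, $a$ is bounded, symmetric and uniformly
elliptic, $b$ is bounded, and $\cL=\partial_t+a\!:\!D^2+b\cdot\nabla$. Constants
depend only on $d$, on these bounds, and on the quantities mentioned.
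\begin{enumerate}[(F1)]
\item (Krylov's estimate, \cite[Chapter VII]{Li}.) Let $a,b$ be smooth and
$0\le g\in C_c^\infty(Q_1)$. The solution of $\cL\varphi=-g$ in $Q_{3/2}$ which
vanishes on the lateral boundary and at the final time satisfies
$0\le\varphi\le C\|g\|_{L^{d+1}}$.
\item (Krylov--Safonov, \cite[Chapter VII]{Li}.) If $\varphi$ is a bounded smooth
solution of $\cL\varphi=0$ on $[s,s+h]\times\R^d$, then
$\|\varphi(s,\cdot)\|_{C^\alpha}\le C_h\|\varphi\|_\infty$ for some $\alpha>0$.
\item (\cite{Kr}.) If $a$ is constant, $D^2(\partial_t-a\!:\!D^2)^{-1}$ is bounded
on $L^q(\R^{1+d})$. If $a$ is uniformly continuous, the solution of
$\cL\varphi=0$ on $[s,t]\times\R^d$ with $\varphi(t,\cdot)=g\in C_c^\infty$ has
$\nabla\varphi$ and $D^2\varphi$ in $L^2$. The bound depends on $g$, on $t-s$ and
on the modulus of continuity of $a$.
\item (De Giorgi--Nash--Moser, \cite[Chapter VI]{Li}.) If
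$u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ locally and
$\partial_tu=\dv(a\nabla u+bu)$ in $Q_r$, then
$\|u\|_{C^\alpha(Q_{r/2})}\le C_r\|u\|_{L^1(Q_r)}$ for some $\alpha>0$.
\item (\cite[Theorem 7.2.1]{SV}.) If $a$ is continuous and $b$ is Borel, the
martingale problem for $\cL$ is well posed.
\end{enumerate}

\begin{lemma}\label{Lheat}
Let $a_0$ be constant with $\lambda I\le a_0\le\Lambda I$. Suppose that
$\partial_ty-a_0\!:\!D^2y=D^2\!:\!F+\dv V$ in a cylinder $Q$ of radius $r$, with
$y,F,V\in L^q(Q)$. Then, for $0<\theta\le1/2$,
\[
\av{|y-\av y{\theta Q}|^q}{\theta Q}^{1/q}
\le C\theta\av{|y|^q}Q^{1/q}+C_\theta\av{(|F|+r|V|)^q}Q^{1/q}.
\]
\end{lemma}

\begin{proof}
By scaling, take $r=1$. Extend $F$ and $V$ by zero, and let $e$ be the heat
potential of $D^2\!:\!F+\dv V$. The gradient of the heat kernel is integrable
over bounded time intervals. Together with (F3) this gives
$\|e\|_{L^q(Q)}\le C(\|F\|_q+\|V\|_q)$. The function $y-e$ solves the homogeneous
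equation, so its oscillation on $\theta Q$ is at most
$C\theta\|y-e\|_{L^q(Q)}$.
\end{proof}

\section{The densities of the frozen equation}\label{S3}

\begin{defi}
Let $Q$ be a cylinder of radius $R$. We denote by $\cF(Q)$ the set of
$w\in L^1(Q)$ which are bounded below by a positive constant and satisfy
\[
\partial_tw=D^2\!:\!(aw)-\dv(bw)\quad\text{in }Q,
\]
for some Borel coefficients with $\frac\lambda2I\le a\le2\Lambda I$ and
$|b|\le2\Lambda/R$.
\end{defi}

\begin{rem}\label{Rmoll}
These classes are stable under restriction and parabolic scaling. They are also
stable under mollification, on a slightly smaller cylinder: $w*\rho$ solves the
equation with the smooth coefficients $(aw)*\rho/w*\rho$ and $(bw)*\rho/w*\rho$,
which obey the same bounds. In the proofs of Propositions \ref{Prh} and
\ref{Pdb} we may therefore take $w,a,b$ smooth.
\end{rem}

\begin{lemma}\label{Lfreeze}
Let $u\in L^1(Q)$ be a local solution on a cylinder $Q$ of radius $R\le1$, with
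$u\ge m\ge0$ a.e. Set $\kappa=2\Lambda(1+m)R$. Then $w=u-m+\kappa\in\cF(Q)$.
\end{lemma}

\begin{proof}
Let $x_0$ be the spatial centre of $Q$ and $M=A(x,u)-A(x_0,m)+\kappa I$. Then
$\partial_tw=D^2\!:\!M-\dv B(x,u)$. Since $|A(x,m)-A(x_0,m)|\le\kappa/2$, we have
$\frac\lambda2wI\le M\le2\Lambda wI$. Also
$|B(x,u)|\le\Lambda u\le\Lambda w/R$. Take $a=M/w$ and $b=B(x,u)/w$.
\end{proof}

\begin{prop}\label{Prh}
If $w\in\cF(2Q)$, then $\av{w^p}Q^{1/p}\le C\av w{2Q}$.
\end{prop}

\begin{proof}
Let $Q=Q_1$, and take $g,\varphi$ as in (F1), with $\|g\|_{d+1}$ equal to a
constant so small that $\varphi\le1$. The function $\psi=\varphi-\varphi^2/4$
satisfies
\[
\cL\psi\le-\tfrac12g-\tfrac12a\nabla\varphi\cdot\nabla\varphi .
\]
Let $\zeta\in C_c^\infty(Q_{3/2})$ be equal to $1$ on $Q_1$. Young's inequality
gives $\cL(\zeta^2\psi)\le-g/2+C$. Since $\iint w\,\cL(\zeta^2\psi)=0$, we obtain
$\iint wg\le C\iint_{Q_{3/2}}w$. The claim follows by duality.
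\end{proof}

\begin{prop}\label{Pdb}
There is $D=D(d,\lambda,\Lambda)$ with the following property. For each
$w\in\cF(Q)$ there is $r_0>0$ such that
\[
\av w{Q_{2r}(P)}\le D\av w{Q_r(P)}\qquad
\text{for all }P\in\tfrac12Q,\ r\le r_0 .
\]
\end{prop}

\begin{proof}
By scaling and translation, $Q$ has radius $1$ and $P=0$. We work in $Q_{1/4}$.
The radius $r_0$ will depend on $w$ only through $\|w\|_{L^1}$ and a lower bound
$w\ge\kappa>0$, so smoothing is harmless.
\begin{enumerate}[1)]
\item Let $L\ge2$, and let $r$ be small in terms of $L$. We claim that
\begin{equation}\label{spread}
\int_{B_{Lr}}w(s)\le C_L\int_{B_r}w(t)
\qquad\text{if }r^2\le t-s\le Lr^2,\quad|s|\le Lr^2 .
\end{equation}
Rescale to $r=1$. Let $\rho$ be the affine function of time with $\rho(s)=4L^2$
and $\rho(t)=1$. Put $\phi=\rho(t')-|x|^2$ and $\psi=e^{N(t'-s)}\phi_+^3$. Using
$|x|^2\ge1-\phi$, we find
\[
\cL\psi\ge e^{N(t'-s)}\phi_+\,(N\phi^2-C_L\phi+12\lambda)\ge0
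\]
for $N=N_L$ large. So $\int w\psi\,dx$ is non-decreasing in time, which gives
\eqref{spread}.

\item Set
\[
I(r)=\int_{B_r}w(-2r^2),\qquad S(r)=\sup_{|t|\le r^2}\int_{B_r}w(t).
\]
By \eqref{spread} with $L=9$, there is $K=K(d,\lambda,\Lambda)\ge d$ such that
\begin{equation}\label{chain}
I(2r)\le2^K\int_{B_r}w(t)\qquad\text{for }-2r^2\le t\le r^2 .
\end{equation}
In particular $I(2r)\le2^KI(r)$.

\item Rescale again to $r=1$. Let $\psi=\chi(x/L)\exp(-\sqrt{1+|x|^2})$, where
$0\le\chi\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. Then
$\cL\psi\le C\psi+Ce^{-L/2}1_{B_L}$, with $C$ independent of $L$. We apply
Gronwall's lemma from time $-3$, and then \eqref{spread} between the times $-3$
and $-2$. In the original scale this gives
\[
S(r)\le C_LI(r)+Ce^{-L/2}S(Lr).
\]
Fix $L$, a power of $2$, with $Ce^{-L/2}\le L^{-K-1}$. Since
$I(Lr)\le L^KI(r)$, iteration up to a fixed small radius yields
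\[
S(r)\le CI(r)+Cr^{K+1}S(1/8).
\]

\item Testing with a fixed cut-off shows that $S(1/8)\le C\|w\|_{L^1}$. On the
other hand $I(r)\ge|B_1|\kappa r^d$. Hence $S(r)\le CI(r)$ for $r\le2r_0$, if
$r_0$ is small. By \eqref{chain},
\[
\iint_{Q_{2r}}w\le8r^2S(2r)\le Cr^2I(2r)\le C\iint_{Q_r}w .\qedhere
\]
\end{enumerate}
\end{proof}

\section{Continuity close to a lower bound}\label{S4}

In this section and the next two, $A$ is of class $C^1$. The next proposition is
the central step. Notice that its smallness condition is only in $L^1$, and that
$u$ is not assumed to be bounded above.

\begin{prop}\label{Peps}
For each $k\ge0$ there are $\eps_k\in(0,1)$ and $C_k$ with the following
property. Let $u$ be a local solution on a cylinder $Q^*$ of radius $R$, and let
$m\in[0,k]$. Suppose that
\[
u\ge m\ \text{ a.e. on }Q^*,\qquad H:=\av{u-m}{Q^*}+R\le\eps_k .
\]
Then $u$ has a continuous version on $\frac14Q^*$, and on that cylinder
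\[
u-m\le C_kH,\qquad|u(P)-u(P')|\le C_kH\,\big(|P-P'|/R\big)^{1/2}.
\]
\end{prop}

We write $z=u-m$ and $E(Q)=\av{|z-\av zQ|^q}Q^{1/q}$. The proof relies on the
following bound for the large values of $z$.

\begin{lemma}\label{Ltail}
There is $c_k\in(0,1/2)$ such that the following holds. Let $0<\ell<h\le1$, and
let $Q\subset Q^*$ have radius $r$, with $\av zQ+r\le c_k\ell$. Then
\[
\av{z^q1_{\{z>h\}}}{Q/2}\le C\,(\ell/h)^{p-q}\,E(Q)^q .
\]
\end{lemma}

\begin{proof}
Choose $c_k<\min\big(20^{-d-2},\,1/(\Lambda(1+k))\big)$. Let $P\in\frac12Q$ be a
Lebesgue point with $z(P)>h$. The function $\rho\mapsto\av z{Q_\rho(P)}$ is
continuous on $(0,r/2]$. It is larger than $\ell$ near $0$ and smaller than
$\ell$ on $[r/20,r/2]$. Let $\rho_P<r/20$ be the largest radius at which it
equals $\ell$.

By Vitali's lemma, there are disjoint cylinders $Q_i$ among the $Q_{\rho_P}(P)$
such that the $5Q_i$ cover all these points $P$. We have $10Q_i\subset Q$ and
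$\av z{10Q_i}\le\ell$. The constant $\kappa$ of Lemma \ref{Lfreeze} for $10Q_i$
is at most $\ell$. So Proposition \ref{Prh} gives
\[
\iint_{5Q_i}z^p\le C\ell^p|Q_i| .
\]
On the other hand $\av z{Q_i}-\av zQ\ge\ell/2$, and by Jensen's inequality
\[
(\ell/2)^q|Q_i|\le\iint_{Q_i}|z-\av zQ|^q .
\]
Since $z^q1_{\{z>h\}}\le h^{q-p}z^p$, summation over $i$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Peps}]
\begin{enumerate}[1)]
\item Let $\omega>0$, to be fixed below. Choose $h\in(0,1]$, depending on $k$ and
$\omega$, such that $|A'(x,s)-A'(x,m)|\le\omega$ for all $x$, all $m\le k$ and
$s\in[m,m+h]$. Let $\ell<h$. Consider a cylinder $Q\subset\frac12Q^*$, of radius
$r$ and spatial centre $x_0$, such that
\begin{equation}\label{small}
\av zQ+r\le c_k\ell .
\end{equation}
Set $y=z-\av zQ$ and $a_0=A'(x_0,m)$. Then $y$ solves the equation of
Lemma \ref{Lheat} with
\[
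F=A(x,u)-A(x_0,m+\av zQ)-a_0y,\qquad V=-B(x,u).
\]
Distinguishing the cases $z\le h$ and $z>h$, we get
\[
|F|+r|V|\le\omega|y|+\Lambda z1_{\{z>h\}}+2\Lambda r\,(k+1+|y|).
\]
We apply Lemma \ref{Lheat} on $\frac12Q$ and Lemma \ref{Ltail}. For
$\theta\le1/4$ this yields
\[
E(\theta Q)\le\Big[C\theta+C_\theta\big(\omega+(\ell/h)^{(p-q)/q}+r\big)\Big]E(Q)
+C_\theta(k+1)\,r .
\]
Fix $\theta$ with $C\theta\le\frac12\theta^{1/2}$. Then fix $\omega$, hence $h$,
and then $\ell$, so small that the bracket is at most $\theta^{1/2}$; this is
possible because $r\le\ell$. Thus \eqref{small} implies
\begin{equation}\label{step}
E(\theta Q)\le\theta^{1/2}E(Q)+C_kr .
\end{equation}

\item Let $P\in\frac14Q^*$ and $Q^n=Q_{\theta^nR/4}(P)$. By Lemma \ref{Lfreeze}
and Proposition \ref{Prh}, $E(Q^0)+\av z{Q^0}\le C_kH$. Suppose that
\eqref{small} holds for $Q^0,\dots,Q^{n-1}$. Since $R\le H$, \eqref{step} gives
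\[
E(Q^j)\le C_kH\theta^{j/2},\qquad j\le n .
\]
As $|\av z{Q^{j+1}}-\av z{Q^j}|\le CE(Q^j)$, we also get $\av z{Q^n}\le C_kH$.
These constants do not depend on $n$. So if $\eps_k$ is small, \eqref{small}
holds for $Q^n$, and by induction for all $n$. Campanato's characterization of
H\"older functions concludes the proof.\qedhere
\end{enumerate}
\end{proof}

We now remove the smallness condition. For a local solution $u$ we set
\[
u_*(P)=\lim_{r\downarrow0}\essinf_{Q_r(P)}u\in[0,\infty].
\]

\begin{prop}\label{Pmin}
If $u_*(P_0)<\infty$, then $u$ has a continuous version near $P_0$.
\end{prop}

\begin{proof}
Suppose not. Write $P_0=(t_0,x_0)$, $m=u_*(P_0)$ and $\eps=\eps_m$.
\begin{enumerate}[1)]
\item Take $R_n\downarrow0$, and set
\[
m_n=\essinf_{Q_{R_n}(P_0)}u,\qquad\kappa_n=2\Lambda(1+m_n)R_n,\qquad
\delta_n=m-m_n+2\kappa_n .
\]
Then $\delta_n\to0$, and $w_n=u-m_n+\kappa_n\in\cF(Q_{R_n}(P_0))$. Let
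$r_{0,n}\le R_n/4$ be given by Proposition \ref{Pdb}, and put
$\rho_n=r_{0,n}/n$. The conclusion of Proposition \ref{Peps} fails at $P_0$.
Hence $\av{w_n}{Q_{\rho_n}(P_0)}\ge\eps/2$ for large $n$.

\item By the definition of $m$, there is a Lebesgue point
$P_n=(t_n,x_n)\in Q_{\rho_n}(P_0)$ with $w_n(P_n)\le\delta_n$. The mean of $w_n$
over $Q_r(P_n)$ is continuous in $r$. It tends to $w_n(P_n)$ as $r\to0$, and it
is at least $2^{-d-3}\eps$ at $r=2\rho_n$. For large $n$ it therefore equals
$\sqrt{\delta_n}$ at some $r_n\le2\rho_n$. Define
\[
Z_n(t,x)=\delta_n^{-1/2}\,w_n(t_n+r_n^2t,\,x_n+r_nx).
\]
Then $\av{Z_n}{Q_1}=1$, and $\av{Z_n}{Q_{2^j}}\le D^j$ whenever $2^j\le n/2$.

\item Note that $r_n\le\kappa_n\le\delta_n$. For fixed $j$ and large $n$,
Proposition \ref{Peps} applies on $Q_{2^jr_n}(P_n)$ with the level $m_n$ and with
$H\le(D^j+1)\sqrt{\delta_n}$. So a subsequence of $(Z_n)$ converges locally
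uniformly to a continuous $Z\ge0$ on $\R^{1+d}$, with
\[
Z(0)=0,\qquad\av Z{Q_1}=1 .
\]
In the rescaled variables, $Z_n$ solves
$\partial_tZ_n=D^2\!:\!F_n-\dv V_n$ with
\[
F_n=\delta_n^{-1/2}\big(A(x_n+r_nx,u)-A(x_n,m_n)\big),\qquad
V_n=r_n\delta_n^{-1/2}B .
\]
Since $u-m_n=\sqrt{\delta_n}Z_n-\kappa_n$, we have $F_n\to A'(x_0,m)Z$ and
$V_n\to0$ locally uniformly. Thus $\partial_tZ=A'(x_0,m)\!:\!D^2Z$.

By the strong maximum principle, $Z=0$ for $t\le0$. By Widder's uniqueness
theorem for non-negative solutions of the heat equation, $Z\equiv0$. This
contradicts $\av Z{Q_1}=1$.\qedhere
\end{enumerate}
\end{proof}

\section{On the regularity of distributional solutions}\label{S5}

The following result is a Weyl lemma for \eqref{FP}. It is local, and it may be
useful apart from the uniqueness question.

\begin{theo}\label{Tweyl}
Let $A$ be of class $C^1$ and let $u$ be a local solution on $U$. Then
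$\nabla u\in L^2_{\rm loc}(U)$ and $u$ has a continuous version. For every
cylinder $Q\Subset U$ of radius $r$,
\begin{equation}\label{holder}
\|u\|_{C^\alpha(Q/2)}\le C_r\|u\|_{L^1(Q)},
\end{equation}
where $\alpha>0$ depends only on $d,\lambda,\Lambda$, and $C_r$ also on $r$.
\end{theo}

\begin{proof}
The function $u_*$ is lower semicontinuous, and $u_*\le u$ at Lebesgue points. By
Proposition \ref{Pmin}, the set $G=\{u_*<\infty\}$ is open and has full measure.
Moreover $u_*$ is a version of $u$ which is continuous from $U$ to $[0,\infty]$.
We work with this version.
\begin{enumerate}[1)]
\item We first show that $\nabla u\in L^2_{\rm loc}(G)$. Let
$P_0=(t_0,x_0)\in G$, $u_0=u(P_0)$, $a_0=A'(x_0,u_0)$ and
\[
N=A(x,u)-A(x_0,u_0)-a_0(u-u_0).
\]
Write $\delta_hf=f(t,x+h)-f(t,x)$. Given $\omega>0$, on a small cylinder around
$P_0$ we have $|\delta_hN|\le\omega|\delta_hu|+C'|h|$ for small $h$. Here and
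below in this step, $C'$ is independent of $h$. Let $\zeta$ be a cut-off in that
cylinder and $y=\zeta(u-u_0)$. Then
\[
(\partial_t-a_0\!:\!D^2+1)\,y=D^2\!:\!(\zeta N)+\dv g+g_0,
\]
with $g,g_0$ bounded and compactly supported. The symbol on the left has modulus
at least $1+\lambda|\xi|^2$. By Plancherel's theorem,
\[
\|\delta_hy\|_2\le C\|\delta_h(\zeta N)\|_2+C'|h|
\le C\omega\|\delta_hy\|_2+C'|h| .
\]
With $C\omega\le1/2$ we get $\nabla y\in L^2$. Taking difference quotients of
$A(x,u)$, we see that in $G$
\begin{equation}\label{divform}
\partial_tu=\dv J,\qquad J:=\dv[A(x,u)]-B(x,u)=A'(x,u)\nabla u+c,
\qquad|c|\le Cu .
\end{equation}

\item Let $\beta\in C^2([0,\infty))$ have $\beta''$ of compact support. We claim
that, for every $\varphi\in C_c^\infty(U)$,
\begin{equation}\label{renorm}
-\iint\beta(u)\partial_t\varphi
+\iint\beta''(u)\,(\varphi J-A\nabla\varphi)\cdot\nabla u
=\iint\beta'(u)\,(A\!:\!D^2\varphi+B\cdot\nabla\varphi).
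\end{equation}
If $\beta$ is affine, this is the equation on $U$. If $\beta$ vanishes on
$[k,\infty)$, all integrands are supported in
$\{u\le k\}\cap{\rm supp}\,\varphi$, which is a compact subset of $G$. We then
test \eqref{divform} with $\beta'(u)\varphi$, and integrate by parts in the term
$\beta'(u)\dv[A]\cdot\nabla\varphi$. A general $\beta$ is a sum of functions of
these two types.

\item Suppose that $u\in L^s_{\rm loc}(U)$ for some $s>1$. Take
$\beta(0)=\beta'(0)=0$ and $0\le\beta''(r)\le(1+r)^{s-2}$. Take
$\varphi=\zeta^2\chi(t)$, where $\zeta\in C_c^\infty(U)$ and $\chi$ is a
non-increasing approximation of $1_{\{t<t_1\}}$. Since $|A|+|B|+|c|\le Cu$,
\eqref{renorm} and Young's inequality give
\[
\operatorname*{ess\,sup}_{t_1}\int\zeta^2\beta(u)\,dx
+\iint\zeta^2\beta''(u)|\nabla u|^2
\le C_{s,\zeta}\iint_{{\rm supp}\,\zeta}(1+u)^s .
\]
Let $\beta''$ increase to $(1+r)^{s-2}$. The truncation $u\wedge k$ is constant
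near $U\setminus G$, so it belongs locally to $L^2_tH^1_x$ on all of $U$. Hence
$(1+u\wedge k)^{s/2}$ is locally bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$,
uniformly in $k$. By the parabolic Sobolev inequality,
$u\in L^{s(1+2/d)}_{\rm loc}(U)$.

\item Lemma \ref{Lfreeze} with $m=0$ and Proposition \ref{Prh} allow us to start
step 3) with $s=p$. After finitely many iterations we may take $s=2$. So
$u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ locally in $U$, and therefore
$A(x,u)\in L^2_tH^1_x$ locally. As $G$ has full measure, \eqref{divform} holds in
$U$. Now (F4) gives \eqref{holder}.\qedhere
\end{enumerate}
\end{proof}

\section{The continuously differentiable case}\label{S6}

\begin{theo}\label{Tuniq}
Let $A$ be of class $C^1$. For every finite non-negative measure $\mu$, equation
\eqref{FP} has at most one solution.
\end{theo}

\begin{rem}
For integrable initial densities, and coefficients which also satisfy the
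hypotheses of \cite{BR20}, the solution constructed there is thus the only
non-negative integrable distributional solution.
\end{rem}

\begin{proof}
\begin{enumerate}[1)]
\item Let $u,v$ be two solutions. By Theorem \ref{Tweyl}, they are bounded and
uniformly continuous on each strip $[\tau,t_1]\times\R^d$ with $0<\tau<t_1<T$.
Testing with cut-offs shows that $u(t)$ and $v(t)$ have mass $\mu(\R^d)$, and
that they converge narrowly to $\mu$ as $t\to0$. The difference $z=u-v$ is in
$L^2$ on each strip and solves
\[
\partial_tz=D^2\!:\!(az)-\dv(bz),\qquad a=\int_0^1A'(x,v+sz)\,ds,
\]
with $|b|\le\Lambda$. Here $\lambda I\le a\le\Lambda I$, and $a$ is uniformly
continuous on each strip.

\item Fix $t_1<T$, $g\in C_c^\infty(\R^d)$ and $\tau\le t_1/2$. Let $a_n,b_n$ be
mollifications of $a,b$ on $[\tau,t_1]\times\R^d$. Let $\varphi_n$ be the bounded
smooth solution of
\[
\partial_t\varphi_n+a_n\!:\!D^2\varphi_n+b_n\cdot\nabla\varphi_n=0,\qquad
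\varphi_n(t_1)=g .
\]
Then
\[
\int z(t_1)g-\int z(\tau)\varphi_n(\tau)
=\int_\tau^{t_1}\!\!\int z\,\big((a-a_n)\!:\!D^2\varphi_n
+(b-b_n)\cdot\nabla\varphi_n\big).
\]
By (F3) and dominated convergence, the right-hand side tends to $0$ as
$n\to\infty$.

\item By the maximum principle and (F2), $\|\varphi_n(\tau)\|_{C^\alpha}\le K$,
where $K$ depends on $g$ and $t_1$ but not on $n$ or $\tau$. Therefore
\[
\Big|\int z(t_1)g\Big|\le
\sup_{\|f\|_{C^\alpha}\le K}\Big|\int\big(u(\tau)-v(\tau)\big)f\Big| .
\]
Narrow convergence of non-negative measures is uniform over bounded
equicontinuous families. Letting $\tau\to0$, we get $z(t_1)=0$.\qedhere
\end{enumerate}
\end{proof}

\begin{theo}\label{Tsde}
Let $A$ be of class $C^1$. For every probability $\mu$, any two weak solutions of
\eqref{SDE} have the same law.
\end{theo}

\begin{proof}
By Remark \ref{Rsup} and Theorem \ref{Tuniq}, both processes have the same
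density $u$, which is continuous for $t>0$. So both solve the martingale problem
with coefficients
\[
a=\int_0^1A'(x,su)\,ds,\qquad b=1_{\{u>0\}}B(x,u)/u .
\]
The matrix $a$ is uniformly elliptic, and continuous for $t>0$. At each time
$\tau>0$ the two processes have the same law $u(\tau,x)dx$. By (F5), their laws
agree on $[\tau,t_1]$ for all $t_1<T$. The paths are continuous, so we can let
$\tau\to0$.
\end{proof}

\section{The Lipschitz case}\label{S7}

The constants in \eqref{holder} do not involve the modulus of continuity of $A'$.
One might therefore expect Assumption \ref{A} to be sufficient for uniqueness.
It is not.

\begin{theo}\label{Tnon}
Let $d\ge2$ and $B=0$. There is a map
\[
A(r)=\diag(A_1(r),A_2(r),r,\dots,r),\qquad A(r)=rI\ \text{ for }r\notin(1,2),
\]
which satisfies Assumption \ref{A} for some $\lambda,\Lambda$ and has the
following property. Let $\mu$ be a finite non-negative measure for which
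$\mu\le dx$ fails, and let $v=e^{t\Delta}\mu$. Then \eqref{FP} has infinitely many
solutions $u$ with
\[
|u-v|\le1_{\{1<v<2\}} .
\]
If $\mu$ is a probability, \eqref{SDE} has infinitely many weak solutions with
pairwise different marginal laws.
\end{theo}

\begin{rem}
\begin{enumerate}
\item The coefficient $\sigma$ is bounded, Lipschitz, diagonal and uniformly
elliptic. The measure $\mu$ may have a smooth compactly supported density, and
then all these solutions are bounded.
\item In that case, the difference of two of them is a non-zero bounded solution
of $\partial_tz=D^2\!:\!(az)$ with $z(0)=0$. It has bounded support, and $a$ is
measurable, diagonal and uniformly elliptic. So the scalar uniqueness lemmas of
\cite{BlRR,BeR,BRR} have no matrix analogue, already for $d=2$. The same lemmas
show that there is no bounded example for $d=1$.
\end{enumerate}
\end{rem}

We regard $(u,A_1(u),A_2(u))$ as an unknown with values in a curve of $\R^3$,
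subject to one linear differential constraint. A segment of $\R^3$ is called
{\bf flat} if one of the three coordinates is constant on it. We put
$\one=(1,1,1)$. The following statement is proved in the Appendix.

\begin{prop}\label{Pgeo}
There are increasing bi-Lipschitz bijections $A_1,A_2$ of $[1,2]$ and an open set
$\cU\subset(1,2)^3$ with the following properties, where
$\Gamma=\{(r,A_1(r),A_2(r)):1\le r\le2\}$.
\begin{enumerate}[i)]
\item $r\one\in\cU$ for all $r\in(1,2)$.
\item If $\Phi:\cU\to\R$ is convex on every flat segment contained in $\cU$, and
$0\le\Phi\le\dist(\cdot,\Gamma)$, then $\Phi\equiv0$.
\end{enumerate}
\end{prop}

This defines $A$. We introduce the operators
\[
\cD_1=-\partial_t+\sum_{i\ge3}\partial_i^2,\qquad\cD_2=\partial_1^2,\qquad
\cD_3=\partial_2^2 .
\]
Let $\cW(U)$ be the set of $w\in C_c^\infty(U;\R^3)$ with $\sum_k\cD_kw_k=0$. This
constraint is invariant under translations and parabolic dilations. Testing it
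with $t$, $x_1^2$ and $x_2^2$ shows that every $w\in\cW(U)$ has integral zero.
With $\square=(0,1)^{1+d}$, we define for $y\in\cU$
\[
\Phi(y)=\inf\Big\{\iint_\square\dist(y+w,\Gamma):\
w\in\cW(\square),\ y+w\text{ takes values in }\cU\Big\}.
\]

\begin{lemma}\label{Lglue}
Let $U$ be open with finite measure, and let $Y:U\to\cU$ be continuous with
$\Phi(Y)\le c$. Then there are $w^n\in\cW(U)$, tending weakly to $0$ in $L^2$,
such that $Y+w^n$ takes values in $\cU$ and
\[
\limsup_n\iint_U\dist(Y+w^n,\Gamma)\le c|U| .
\]
\end{lemma}

\begin{proof}
Let $\eps>0$, and let $K\subset U$ be compact with $|U\setminus K|<\eps$. For each
$y\in Y(K)$ choose a competitor $w_y$ for $\Phi(y)$ whose integral is less than
$c+\eps$. Choose $\rho_y<\eps$ such that $y'+w_y$ takes values in $\cU$ whenever
$|y'-y|<2\rho_y$. Finitely many balls $B(y,\rho_y)$ cover $Y(K)$.

Tile $\R^{1+d}$ by boxes with sides $n^{-2},n^{-1},\dots,n^{-1}$. For large $n$,
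each box meeting $K$ lies in $U$ and is mapped by $Y$ into one of the balls
$B(y,2\rho_y)$. On such a box let $w^n$ be the rescaled copy of $w_y$, and let
$w^n=0$ elsewhere. Then
\[
\iint_U\dist(Y+w^n,\Gamma)\le(c+3\eps)|U|+2\eps .
\]
The $w^n$ are uniformly bounded and have mean zero on each box, so they tend
weakly to $0$. A diagonal argument in $\eps$ concludes the proof.
\end{proof}

\begin{lemma}\label{Lzero}
$\Phi\equiv0$ on $\cU$.
\end{lemma}

\begin{proof}
Clearly $0\le\Phi\le\dist(\cdot,\Gamma)$, so by Proposition \ref{Pgeo} ii) it is
enough to prove convexity on flat segments. Let $[y^-,y^+]\subset\cU$, where
$\xi=y^+-y^-$ has $\xi_k=0$. Let $y=y^-+\theta\xi$ with $0<\theta<1$, and let
$\eps>0$.

Take a smooth $1$-periodic function $h:\R\to[-\theta,1-\theta]$ of mean zero. We
require that, in each period, $h=1-\theta$ on an interval of length
$\theta-\eps$ and $h=-\theta$ on an interval of length $1-\theta-\eps$. Let $s$
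be the variable $t$, $x_1$ or $x_2$, according as $k=1$, $2$ or $3$. Using
periodic primitives of $h$, we find a function $\phi_N$ of $s$ alone such that
\[
\cD_k\phi_N=h(Ns),\qquad\phi_N=O(1/N),\qquad
\phi_N'=O(1/N)\ \text{ if }k\ne1 .
\]
Let $\chi\in C_c^\infty(\square;[0,1])$ be equal to $1$ on an open cube
$\square'$ of measure $1-\eps$. Define
\[
w=\xi\,\cD_k(\chi\phi_N)-e_k\sum_{l\ne k}\xi_l\,\cD_l(\chi\phi_N)
\ \in\cW(\square),
\]
where $e_k$ is the $k$-th basis vector of $\R^3$.

For $l\ne k$, the operator $\cD_l$ contains no derivative in $s$. Hence
$w=\chi h(Ns)\xi+O(1/N)$, and $w=h(Ns)\xi$ on $\square'$. For a large integer $N$,
the function $y+w$ takes values in $\cU$. It equals $y^+$ and $y^-$ on open sets
of measure at least $\theta-2\eps$ and $1-\theta-2\eps$ respectively. Applying
Lemma \ref{Lglue} on these two sets, we obtain
\[
\Phi(y)\le\theta\Phi(y^+)+(1-\theta)\Phi(y^-)+C\eps .\qedhere
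\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tnon}]
\begin{enumerate}[1)]
\item The set $\Omega=\{0<t<T,\ 1<v<2\}$ is open and has finite measure. It is not
empty, because $v$ exceeds $1$ somewhere and tends to $0$ as $|x|\to\infty$. Let
\[
\mathcal X_0=\{v\one+w:\ w\in\cW(\Omega),\
v\one+w\text{ takes values in }\cU\text{ on }\Omega\}.
\]
By Proposition \ref{Pgeo} i), $v\one\in\mathcal X_0$. The weak closure
$\mathcal X$ of $\mathcal X_0$ in $L^2(\Omega;\R^3)$ is a compact metrizable
space. The $L^2$ norm is lower semicontinuous on it. By Baire's theorem, the set
$\mathcal X_*$ of points of continuity of the norm is dense in $\mathcal X$.

\item Let $Y\in\mathcal X_*$. By Lemmas \ref{Lglue} and \ref{Lzero} and a diagonal
argument, there are $Y^n\in\mathcal X_0$ converging weakly to $Y$ with
$\iint_\Omega\dist(Y^n,\Gamma)\to0$. The norms converge as well, so $Y^n\to Y$
strongly. Hence $Y\in\Gamma$ a.e.\ on $\Omega$.

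Extend $Y$ by $v\one$ outside $\Omega$, and set $u=Y_1$. Then
$Y=(u,A_1(u),A_2(u))$ a.e., and $|u-v|\le1_\Omega$. For every
$\varphi\in C_c^\infty([0,T)\times\R^d)$ and $w\in\cW(\Omega)$ we have
$\sum_k\iint w_k\cD_k^*\varphi=0$. This identity passes to the limit $Y-v\one$.
Adding to it the weak form of the heat equation for $v$, we see that $u$ solves
\eqref{FP}.

\item The set $\mathcal X_0$ contains a segment $\{v\one+sw:|s|\le1\}$ with
$w_1\ne0$. Indeed, one can take $w=(\cD_2\phi,-\cD_1\phi,0)$ with a small non-zero
$\phi\in C_c^\infty(\Omega)$. Since $\mathcal X_*$ is dense, its elements have
infinitely many different first components. The assertion on \eqref{SDE} follows
from Remark \ref{Rsup}.\qedhere
\end{enumerate}
\end{proof}

\appendix
\section{Technicalities: proof of Proposition \ref{Pgeo}}

We first construct an unbounded periodic configuration, and then compress it into
the cube $(1,2)^3$. Three small positive parameters $\delta,\eta,\gamma$ are
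chosen, in this order.

\medskip\noindent
1) \emph{A periodic curve.} Let $\Sigma:\R\to\R^3$ be the staircase which passes
through $0$ at time $0$ and moves with velocity $e_1,e_2,e_3$ on
$[0,1],[1,2],[2,3]$, and so on periodically. Put
$\Gamma_0(s)=\Sigma(s)+\eta s\one$. Each coordinate of $\Gamma_0$ has slope in
$[\eta,1+\eta]$, and any two coordinates differ by at most $1$. The affine maps
\[
\tau(y)=(y_3+1,y_1,y_2)+\eta\one,\qquad
\iota(y)=(1-y_2,1-y_1,-y_3)+2\eta\one
\]
satisfy $\tau\Gamma_0(s)=\Gamma_0(s+1)$ and $\iota\Gamma_0(s)=\Gamma_0(2-s)$. The
group $\mathcal G$ they generate preserves the curve and the class of flat
segments.

It also preserves the axis $\ell(b)=(b+\frac13,b,b-\frac13)$, $b\in\R$. On the
axis, $\iota$ and $\tau\iota$ act as the reflections in the two endpoints of
\[
\mathcal I=\big[\tfrac13+\eta,\ \tfrac12+\tfrac32\eta\big].
\]
So the images of $\ell(\mathcal I)$ under $\mathcal G$ cover the axis.

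\medskip\noindent
2) \emph{A family of triangles.} Consider the following three points of a single
$\mathcal G$-orbit:
\begin{align*}
R&=(2\delta,\ \delta,\ 2\eta),\\
L=\iota R&=(1-\delta+2\eta,\ 1-2\delta+2\eta,\ 0),\\
L'=\tau L&=(1+\eta,\ 1-\delta+3\eta,\ 1-2\delta+3\eta).
\end{align*}
The segment from $\Gamma_0(0)=0$ to $L$ is flat, since $y_3$ is constant on it.
The segment from $\Gamma_0(1)=(1+\eta,\eta,\eta)$ to $L'$ is flat, since $y_1$ is
constant on it. For $\delta/2<b<3/5$, let $T_1(b)$, $T_2(b)$, $T_3(b)$ be the
points where the plane $\{y_2=b\}$ meets the first segment, the second segment and
the curve $\Gamma_0$. Put $\nu=(1-\delta)/(1-2\delta)$ and $s=(1+b)/(1+\eta)<2$.
In the coordinates $(y_1,y_3)$,
\[
T_1=(\nu b+O(\eta),\,0),\qquad T_2=(1+\eta,\,b/\nu+O(\eta)),\qquad
T_3=(1+\eta s,\,\eta s).
\]
Let $\mathcal T$ be the union over $b$ of the open triangles $T_1T_2T_3$. It is an
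open subset of $\R^3$. We claim that
\begin{equation}\label{inside}
\{R\}\cup\ell(\mathcal I)\subset\mathcal T
\end{equation}
if $\delta$ is small and $\eta$ is small in terms of $\delta$.

In the limit $\eta=0$, a point lies strictly on the inner side of the edges
$T_2T_3$ and $T_1T_2$ when
\[
y_1<1\qquad\text{and}\qquad y_3(1-\nu b)<\frac b\nu\,(y_1-\nu b).
\]
For $R$ we have $b=\delta$ and $(y_1,y_3)=(2\delta,0)$, and both inequalities
hold because $\nu<2$. For $\ell(b)$ with $\frac13\le b\le\frac12$ the first is
clear. The second reduces for $\nu=1$ to $b^2-b+\frac13>0$, so it holds for small
$\delta$. By compactness, these strict inequalities persist for small $\eta$.

It remains to consider the lower edge $T_1T_3$, on which $y_3<2\eta$. This settles
the case of $R$, and that of $\ell(b)$ with $b\ge\frac13+2\eta$. Let now
$b\in[\frac13+\eta,\frac13+2\eta]$. As $\delta,\eta\to0$, we have $s\to\frac43$,
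and the abscissae of $T_1$, $\ell(b)$, $T_3$ tend to $\frac13,\frac23,1$. So the
height of the edge at the abscissa of $\ell(b)$ is $(\frac23+o(1))\eta$. This is
less than $\eta\le b-\frac13$, and \eqref{inside} follows.

We now fix $\delta$ and $\eta$. We also fix an open neighbourhood $\mathcal N$ of
$\{R\}\cup\ell(\mathcal I)$ whose closure is a compact subset of $\mathcal T$.

\medskip\noindent
3) \emph{Compression.} Let $\vartheta(s)=1+(1+e^{-\gamma s})^{-1}$. This is an
increasing bijection from $\R$ to $(1,2)$, with
$|\vartheta''|\le\gamma\vartheta'$. Set
\[
\Theta(y)=\big(\vartheta(y_1-\tfrac13),\,\vartheta(y_2),\,
\vartheta(y_3+\tfrac13)\big),
\]
and let $\Gamma$ be the closure of $\Theta(\Gamma_0(\R))$. The derivatives of the
three coordinates of $\Theta\circ\Gamma_0$ have ratios bounded above and below.
So $\Gamma$ has the form stated in Proposition \ref{Pgeo}. Moreover
$\Theta(\ell(b))=\vartheta(b)\one$.

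For $g\in\mathcal G$, let $\mathcal P_g$ be the first order Taylor polynomial of
$\Theta\circ g$ at $0$. Its linear part is a permutation matrix times an
invertible diagonal matrix. So $\mathcal P_g$ preserves flat segments and
barycentric coordinates. The map $\mathcal P_g^{-1}\circ\Theta\circ g$ acts on
each coordinate by a function of the form
\[
s\mapsto\pm\frac{\vartheta(c\pm s)-\vartheta(c)}{\vartheta'(c)} .
\]
As $\gamma\to0$, it converges to the identity on bounded sets, uniformly in $g$.
Being coordinatewise, it preserves equalities between corresponding coordinates
of two points.

We may thus repeat the construction of the triangles, starting from the images
under $\Theta\circ g$ of $L$, $L'$, $\Gamma_0(0)$, $\Gamma_0(1)$ and of the
curve. The barycentric coordinates of the images of points of $\mathcal N$
converge to the original ones as $\gamma\to0$, uniformly on $\mathcal N$ and in
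$g$. We fix $\gamma$ small, and obtain $\theta_0>0$ such that every point $y$ of
the open set $\mathcal V=\Theta(\mathcal G\mathcal N)$ can be written as
\begin{equation}\label{dec}
y=\theta T_3+(1-\theta)y',\qquad y'\in[T_1,T_2],\qquad\theta_0\le\theta<1 .
\end{equation}
Here $T_1,T_2,T_3$ have one coordinate in common, and $T_3\in\Gamma$. Each of
$T_1,T_2$ is an interior point of a flat segment joining a point of $\Gamma$ to a
point of $\mathcal V$. The latter holds because $L$ and $L'$ belong to the orbit
of $R\in\mathcal N$.

\medskip\noindent
4) \emph{Conclusion.} Let $\cU$ be the smallest set which contains $\mathcal V$
and is stable under the following two operations.
\begin{enumerate}[a)]
\item If $y,y'\in\cU$ and $[y,y']$ is flat, add $[y,y']$.
\item If $y\in\cU$, $\pi\in\Gamma$ and $[\pi,y]$ is flat, add $(\pi,y]$.
\end{enumerate}
Clearly $\cU\subset(1,2)^3$. Both operations take open sets to open sets. For a),
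translate both endpoints. For b), $\pi=\pi_k(y_k)$ is the point of $\Gamma$ whose
$k$-th coordinate is $y_k$, for some $k$. For $0<s\le1$, the map
$y\mapsto\pi_k(y_k)+s(y-\pi_k(y_k))$ is a homeomorphism of the slab
$\{1<y_k<2\}$. Hence $\cU$ is open. Property i) holds because $\mathcal V$
contains the image of the whole axis.

Let $\Phi$ be as in ii), and let $M=\sup_{\mathcal V}\Phi<\infty$. Along a segment
as in b), $\Phi$ is convex and tends to $0$ at $\pi$. So
\begin{equation}\label{shed}
\Phi(\pi+s(y-\pi))\le s\,\Phi(y),\qquad0<s\le1 .
\end{equation}
The set $\{\Phi\le M\}$ is therefore stable under a) and b), and so it equals
$\cU$. In \eqref{dec} we have $T_1,T_2\in\cU$ by b), and then $y'\in\cU$ by a).
Applying \eqref{shed} to the flat segment $[T_3,y']$ gives
$\Phi(y)\le(1-\theta_0)M$ for every $y\in\mathcal V$. Thus $M=0$, and
$\Phi\equiv0$ on $\cU$.\qed

\end{document}
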